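\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbf E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Complete energy cascade for the periodic cubic NLS equation]{Complete energy cascade and exact growth rate for the periodic cubic Schr\"odinger equation with a static potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

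\begin{abstract}
Solutions whose $H^s$ norms are comparable to $t^{s-1}$ at all large times, $1<s<2$, are constructed for the focusing cubic Schr\"odinger equation on $\T^2$ with small mass and an arbitrarily small, time-independent, H\"older continuous multiplicative potential. Up to a phase, they converge uniformly to a stationary state, while all of their excess energy escapes to infinite frequency. The same happens without any potential on a three-dimensional torus with a nearly flat metric. The cascade is driven by three-wave resonances that realize the dyadic shell model of turbulence inside the equation.
\end{abstract}

\maketitle

\section{Introduction and Results}

This paper concerns the Cauchy problem for the cubic nonlinear Schr\"odinger (NLS) equation
\begin{equation}\label{nls}
iu_t+\Delta u=V(x)u-|u|^2u,\qquad u(x,0)=u_0(x)\in H^s(\T^2),
\end{equation}
where $\T=\mathbb R/2\pi\Z$ and the potential $V$ is real and independent of time. The mass and the energy,
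\[
M(u)=\int_{\T^2}|u|^2,\qquad E(u)=\int_{\T^2}\Big[\tfrac12|\nabla u|^2+\tfrac12V|u|^2-\tfrac14|u|^4\Big],
\]
are conserved, and they control the $H^1$ norm when the mass is small. Growth of the $H^s$ norm with $s>1$ then measures the transport of energy to high frequencies.

Polynomial upper bounds for such growth go back to Bourgain \cite{b96} and Staffilani \cite{st}. For the cubic equation on $\T^2$ with $V=0$ and integer $s$, Planchon, Tzvetkov and Visciglia \cite{ptv} proved the bound $t^{s-1+\eps}$. Isom, Mantzavinos and Stefanov \cite{ims} derived the bound $t^{2(s-1)+\eps}$ for the periodic derivative NLS equation from a nonlinear smoothing effect. The arguments behind these bounds limit the energy that can cross a given frequency in unit time, and they allow for the worst case to occur at every step. It is natural to ask whether a solution can really behave in this way. Bourgain \cite{b96,b00} asked whether unbounded orbits exist at all for the defocusing cubic equation, and expected any growth to be slower than every power of $t$.

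Colliander, Keel, Staffilani, Takaoka and Tao \cite{ckstt} obtained growth by an arbitrary finite factor, and Guardia and Kaloshin \cite{gk} estimated the time this takes. Guardia \cite{gu} extended the result to convolution potentials and noted that the case of multiplicative potentials was open. Unbounded orbits were found for modified nonlinearities \cite{b96,ha}, on $\mathbb R\times\T^2$ \cite{hptv}, for the Szeg\H{o} equation \cite{gg}, and with time-dependent potentials \cite{cb}. Very recently, Chen constructed infinite cascades for the periodic half-wave equation \cite{ch1} and for the defocusing cubic NLS equation on $\T^2$ with $V=0$ \cite{ch2}.

Unboundedness in $H^s$ can be caused by a vanishing fraction of the energy, along a sparse sequence of times. The physical picture of Zakharov, Pushkarev, Shvets and Yan'kov \cite{zpsy} for focusing equations is much stronger (see \cite{cha} for a probabilistic version). In it, the mass collects in a stationary state and \emph{all} the remaining energy leaves for infinite frequency. We construct solutions of \eqref{nls} that do this, and we determine their growth rate at all times. To our knowledge, neither has been done before for a cubic Schr\"odinger equation with local, time-independent coefficients on a compact manifold.

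\vskip 2mm
\noindent\textbf{Notation.} The following conventions are used throughout.
\begin{itemize}
\item We write $A\lesssim B$ if $A\le CB$, and $A\sim B$ if $A\lesssim B\lesssim A$. The torus has total measure one, and $f=\sum\hat f(j)e^{ij\cdot x}$. A function is \emph{symmetric} if it is invariant under the eight signed permutations of $(x_1,x_2)$.

\item For a finite set $S\subset\Z^2$, let
\[
\|f\|_{\cW(S)}=\sup_{R\ge0}\,(1+R)\sum_{\operatorname{dist}(j,S)\ge R}|\hat f(j)|,\qquad \cW=\cW(\{0\}).
\]
Then $\|f_1f_2\|_{\cW(S)}\le4\|f_1\|_{\cW}\|f_2\|_{\cW(S)}$. Elements of $\cW$ belong to $C^\vartheta$ for every $\vartheta<1$ and are multipliers of $H^{3/4}$. The eigenfunctions considered below lie in $H^2$, so their Fourier series converge absolutely. By their equations they then satisfy $\sum|j|^2|\hat f(j)|<\infty$, so all these norms are finite.

\item Let $Z$ be real with $\|Z\|_\cW\lesssim\eps\ll1$, let $\chi$ be the ground state of $-\Delta+Z$ with mean one, and let $\lambda$ be its eigenvalue. The identity $(|j|^2-\lambda)\hat\chi(j)=-\widehat{Z\chi}(j)$ gives
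\begin{equation}\label{ground}
\|\chi-1\|_\cW+\|\nabla^2\chi\|_\cW\lesssim\eps,\qquad \lambda=\hat Z(0)-\sum_{K\ne0}\frac{|\hat Z(K)|^2}{|K|^2}+O(\eps^3).
\end{equation}

\item Let $W$ be real and symmetric with $\|W\|_\cW\lesssim\eps$, and suppose that the lowest eigenvalue of $L=-\Delta+W$ is zero. We denote by $\ph>0$ the ground state with $\|\ph\|_{L^2}^2=\rho:=3\eps^2$, and we study
\begin{equation}\label{aux}
iv_t=Lv-c(x)\big(|v|^2-\ph^2\big)v,\qquad\text{where } c=1 \text{ or } c=\rho/\ph^2 .
\end{equation}
For $c=1$, this is \eqref{nls} with $V=W+\ph^2$.
\end{itemize}

\vskip 2mm
Our first result is spectral. It provides a potential for which the linearization at $\ph$ has an infinite chain of frequencies, each exactly twice the previous one, and for which the competing resonances are harmless.

\begin{theorem}[Resonant chain]\label{t-chain}
For either choice of $c$ and every sufficiently small $\eps>0$, there is a potential $W$ as above for which properties \textup{(R1)--(R4)} of Section \ref{s-red} hold.
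\end{theorem}

The chain carries the cascade described in our main result.

\begin{theorem}[Complete cascade]\label{t-main}
For every $\vartheta<1$, there are a real potential $V$, arbitrarily small in $C^\vartheta(\T^2)$, and an arbitrarily small stationary solution $\ph>0$ of \eqref{nls} with the following property. For every $s\in(1,2)$ and all sufficiently small $\delta>0$, there are a solution $u\in C([0,\infty);H^s(\T^2))$ of \eqref{nls} and a real function $\theta(t)$ such that
\begin{equation}\label{rate}
\|u(t)-e^{i\theta(t)}\ph\|_{H^\sigma}\sim\delta\,(1+\delta t)^{\sigma-1},\qquad t\ge0,\quad 1\le\sigma\le s,
\end{equation}
with constants depending only on $V$ and $s$. Moreover, as $t\to\infty$,
\begin{equation}\label{unif}
\|u(t)-e^{i\theta(t)}\ph\|_{L^\infty}\to0,
\end{equation}
whereas $\frac12\|\nabla(u(t)-e^{i\theta(t)}\ph)\|_{L^2}^2\to E(u_0)-E(\ph)>0$.
\end{theorem}

In particular, $\|u(t)\|_{H^s}\sim t^{s-1}$ for all large $t$, and the orbit is not precompact in $H^1$. The potential can be traded for a small change of geometry.

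\begin{theorem}[Complete cascade without potential]\label{t-metric}
For every $\vartheta<1$, there are a metric $\mathfrak g$ on $\T^3$, arbitrarily close to the flat one in $C^{2,\vartheta}$, and a small constant $\rho>0$ with the following property. For every $s\in(1,2)$ and all sufficiently small $\delta>0$, the equation
\[
iu_t+\Delta_{\mathfrak g}u=-|u|^2u
\]
has a solution $u\in C([0,\infty);H^s(\T^3))$ that satisfies \eqref{rate} and \eqref{unif} with $\ph$ replaced by $\sqrt\rho$.
\end{theorem}

\begin{remark}
The exponent $s-1$ is that of the upper bound in \cite{ptv}. The energy of our solutions sits at frequencies of size $\delta t$, so they keep the pace that this bound allows. In particular, no bound $t^{\kappa}$ with $\kappa<s-1$ holds for \eqref{nls} in the class of small H\"older potentials.
\end{remark}

\begin{remark}
The potential and the metric are specially constructed, and the focusing sign is used in \eqref{Edir}. We do not treat $V=0$ on the flat torus, the defocusing sign, or data in $H^s$ with $s\ge2$.
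\end{remark}

Three-wave interactions on the background of a condensate are classical in wave turbulence \cite{dnpz}. Along our chain they reduce to the dyadic model $\dot a_n=a_{n-1}^2-2a_na_{n+1}$ of Desnyansky and Novikov \cite{dn}, here with constant couplings. For its positive and self-similar solutions, see \cite{kp,che,bfm}. Tao \cite{tao} embedded a shell model in an averaged Navier--Stokes equation, whereas here the nonlinearity is left untouched. We also borrow the removal of the phase from Faou, Gauckler and Lubich \cite{fgl}, the correction term in Lemma \ref{l-upper} from Cheskidov \cite{che}, and the idea of integrating backward from $t=\infty$ from Merle \cite{me} (see also \cite{ch1}).

Two difficulties are specific to our problem. First, the resonances must be exact at every scale, since a detuned mode would retain some energy forever. This leads to the inverse spectral problem solved in Theorem \ref{t-chain}. Second, the dyadic model is useful only while its amplitudes are positive, and the error terms have no sign. Positivity is secured by Lemma \ref{l-dip}, which limits how fast a small amplitude can be drained.

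\vskip 2mm
\noindent\textbf{Structure of the paper.} Section \ref{s-red} reduces \eqref{aux} to a system of oscillators. Section \ref{s-est} contains the estimates for its time-$2\pi$ map and for the forced dyadic model. Theorem \ref{t-chain} is proved in Section \ref{s-chain}, and Theorems \ref{t-main} and \ref{t-metric} in Section \ref{s-main}.

\section{Removal of the Phase and Diagonalization}\label{s-red}

Let $X$ be the space of symmetric $w\in L^2(\T^2;\mathbb C)$ orthogonal to $\ph$, and let $\Pi$ be the orthogonal projection onto $X$. Put $b=-c\ph^2$. By \eqref{ground}, the functions $\ph$, $c$ and $b$ are $C^2$, and
\begin{equation}\label{coeff}
\|\ph/\sqrt\rho-1\|_\cW+\|c-1\|_\cW\lesssim\eps,\qquad\|b+\rho\|_\cW\lesssim\eps^3 .
\end{equation}
We look for solutions of \eqref{aux} of the form
\begin{equation}\label{ansatz}
v=e^{i\theta(t)}(\beta\ph+w),\qquad w\in X,\qquad \beta=\big(1-\|w\|_{L^2}^2/\rho\big)^{1/2}.
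\end{equation}
With $G=-c(|\beta\ph+w|^2-\ph^2)(\beta\ph+w)$, it suffices to solve
\[
i\dot w=Lw+\Pi G+\dot\theta w,\qquad \dot\theta=-\Re\langle G,\ph\rangle/(\beta\rho).
\]
Indeed, the only remaining component of \eqref{aux} is $\rho\dot\beta=\Im\langle G,\ph\rangle$, which follows from the first equation and from $\Im\langle G,\beta\ph+w\rangle=0$. Expanding in powers of $w$, we obtain
\begin{equation}\label{weq}
\dot w=\cA w+F_2(w,w)+F_3(w),\qquad \cA w=-i\big(Lw+2\Pi(b\Re w)\big).
\end{equation}
Here $F_2$ is symmetric and real-bilinear. It is given by $F_2(w,w)=-i\nabla H_3(w)$, where the gradient is taken in $X$ with respect to $\Re\langle\cdot,\cdot\rangle$ and
\begin{equation}\label{H3}
H_3(w)=-\int c\ph\,|w|^2\Re w-\rho^{-1}\|w\|_{L^2}^2\langle b\ph,\Re w\rangle .
\end{equation}
The remainder $F_3$ is a finite sum of terms of total order at least three in $w$. Each is the projection of a fixed $C^2$ function times a monomial in $w,\bar w$ of degree at most three, multiplied by a smooth function of integrals of such products.

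On the real functions in $X$ we have $L\ge1/2$. Put $L_+=L+2\Pi b$ and $\Omega=(L^{1/2}L_+L^{1/2})^{1/2}$. Since $\frac12L^2\le\Omega^2\le2L^2$ and the square root is operator monotone, $\Omega$ and $L$ are comparable as forms. Let $(\phi_\alpha)$ be an orthonormal eigenbasis of $\Omega$. We call its eigenvalues $\omega_\alpha$ the \emph{frequencies}. The real functions $p_\alpha=\omega_\alpha^{-1/2}L^{1/2}\phi_\alpha$ and $q_\alpha=\omega_\alpha^{1/2}L^{-1/2}\phi_\alpha$ form dual Riesz bases, and
\[
Lq_\alpha=\omega_\alpha p_\alpha,\qquad L_+p_\alpha=\omega_\alpha q_\alpha .
\]
We identify $w=\sum(\Re z_\alpha\,p_\alpha+i\Im z_\alpha\,q_\alpha)$ with $z=(z_\alpha)\in\ell^2$, and write $\|w\|=\|z\|_{\ell^2}\sim\|w\|_{L^2}$. These coordinates are canonical. In them, $\cA=-i\Omega$ is diagonal and $F_2(z,z)_\alpha=-2i\,\partial H_3/\partial\bar z_\alpha$. Also $\|\Omega z\|\sim\|w\|_{H^2}$, so that by interpolation
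\begin{equation}\label{sob}
\|\Omega^{\sigma/2}z\|\sim\|w\|_{H^\sigma},\qquad0\le\sigma\le2 .
\end{equation}

Theorem \ref{t-chain} asserts that there are $n_0\in\mathbb N$ and $\delta_0,C>0$ with the following properties. We also write $H_3$ for the symmetric trilinear form associated with \eqref{H3}.
\begin{enumerate}
\item[(R1)] For every $n\ge0$, the number $\omega_n=2^{n_0+n}$ is a simple frequency. The corresponding $p_n,q_n$ are bounded by $C$ in $L^\infty$ and by $C\omega_n$ in $C^2$. These modes form the \emph{chain}.
\item[(R2)] The coefficient $\Gamma_n$ of $\Re(z_n^2\bar z_{n+1})$ in $H_3$ equals $-\sqrt\rho\,(1+O(\eps))$, with an absolute constant.
\item[(R3)] If $\alpha,\alpha'$ are outside the chain, then $|\omega_\alpha+\omega_{\alpha'}-\omega_n|\ge\delta_0$ for all $n$.
\item[(R4)] Let $\nu=\omega_n\pm\omega_{n'}$. All $\alpha$ outside the chain satisfy $|\omega_\alpha-\nu|\ge\delta_0$, with at most one exception. For the exception, $\omega_\alpha\neq\nu$ and $|H_3(w_n,w_{n'},w_\alpha)|\le C|\omega_\alpha-\nu|$ whenever each $w_\bullet$ is $p_\bullet$ or $iq_\bullet$.
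\end{enumerate}

Let $P$ be the coordinate projection onto the chain, and let $Q=1-P$. We identify a sequence $f=(f_n)_{n\ge0}$ with the chain vector whose coordinates are $z_n=if_n/(2\pi\Gamma_0)$, and we set $g_n=\Gamma_n/\Gamma_0$. Finally, put
\[
U=e^{2\pi\cA},\qquad B(w,w')=\int_0^{2\pi}e^{-\tau\cA}F_2(e^{\tau\cA}w,e^{\tau\cA}w')\,d\tau .
\]
Note that $U$ is the identity on the chain.

\section{A Priori Estimates}\label{s-est}

In this section we assume (R1)--(R4). Fix $s\in(1,2)$ and $\gamma=\min\{\frac1{30},\frac{2-s}4\}$. Time will be counted in periods of length $2\pi$, starting from a large integer $k_0$. Implicit constants may depend on $W$ and $s$, but never on $k_0$. For $t\ge k_0$, let
\[
N_n=2^{n/2},\qquad T_n=k_0N_n,\qquad\mu=t/k_0,\qquad\ell=\log t,\qquad\varpi_n(t)=\min\{1,t/T_n\}^s .
\]
The energy will reach the $n$th mode at a time comparable to $T_n$. Summing geometric series, we find
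\begin{equation}\label{sums}
\sum_n\varpi_n\lesssim\ell,\qquad\sum_n\varpi_n\min\{1,N_n^2/M^2\}\lesssim(\mu/M)^s,\qquad M>0 .
\end{equation}
With $\cB$ the Besov space $B^s_{2,\infty}(\T^2)$, we use the following norms for sequences and for functions:
\[
[f]_t=\sup_n|f_n|/\varpi_n(t),\qquad\|w\|_t=\|w\|_{L^2}+\mu^{-s}\|w\|_\cB .
\]
Since $\cB=(L^2,H^2)_{s/2,\infty}$, for $w\in X$ we have
\begin{equation}\label{besov}
\|w\|_\cB\sim\sup_{M\ge1}M^s\|\Lambda_Mw\|,\qquad\Lambda_M=\cA(\cA-M^2)^{-1}=\Omega(\Omega-iM^2)^{-1}.
\end{equation}
Hence $e^{\tau\cA}$, $P$ and $Q$ are uniformly bounded for $\|\cdot\|_t$, and $[Pw]_t\lesssim\|w\|_t$. Splitting at frequency $\mu$ gives
\begin{equation}\label{split}
\|w\|_{H^\sigma}\lesssim\mu^\sigma\|w\|_t,\qquad0\le\sigma<s .
\end{equation}

\begin{lemma}\label{l-basic}
Let $f$ be a chain vector and $\xi=e^{\tau\cA}f$. For all functions $w,w'$,
\[
\|\xi\|_{L^\infty}\lesssim\ell[f]_t,\qquad\|\xi w\|_t\lesssim\ell[f]_t\|w\|_t,\qquad\|ww'\|_t\lesssim\|w\|_{L^\infty}\|w'\|_t+\|w'\|_{L^\infty}\|w\|_t .
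\]
Moreover, $\|e^{\tau\cA}w\|_{L^4([0,2\pi];L^\infty)}\lesssim t^{3/4}\|w\|_t$ for $w\in X$.
\end{lemma}

\begin{proof}
By (R1) and \eqref{sums}, $\|\xi\|_{L^\infty}\lesssim\ell[f]_t$, and the second differences of $\xi$ with step $1/M$ are $O((\mu/M)^s[f]_t)$. Thus $\|\xi\|_{C^s}\lesssim\ell\mu^s[f]_t$. The product estimates now follow from the standard paraproduct bounds \cite[Chapter 2]{bcd}
\[
\|\xi w\|_\cB\lesssim\|\xi\|_{L^\infty}\|w\|_\cB+\|\xi\|_{C^s}\|w\|_{L^2},\qquad\|ww'\|_\cB\lesssim\|w\|_{L^\infty}\|w'\|_\cB+\|w'\|_{L^\infty}\|w\|_\cB .
\]
Bourgain \cite{b93} proved that $\|e^{i\tau\Delta}w\|_{L^4([0,2\pi]\times\T^2)}\lesssim\|w\|_{H^\sigma}$ for every $\sigma>0$. With the Sobolev embedding, this gives $\|e^{i\tau\Delta}w\|_{L^4L^\infty}\lesssim\|w\|_{H^{3/4}}$. Since $\cA-i\Delta$ is bounded on $H^{3/4}$, Duhamel's formula gives the same bound for $e^{\tau\cA}$. We conclude by \eqref{split}.
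\end{proof}

\begin{lemma}\label{l-map}
Fix $C_*>0$, and let $k\ge k_0$ with $k_0$ large. Let $a$ be a chain vector with $[a]_k\le C_*/k$, and let $w_1\in X$ satisfy $\|w_1\|_k\le k^{-2+3\gamma}$. Then \eqref{weq} has a solution on $[0,2\pi]$ with $w(0)=a+w_1$ and
\begin{equation}\label{close}
\|w(\tau)-e^{\tau\cA}a\|_k\lesssim k^{-2+3\gamma}.
\end{equation}
It depends continuously on $w(0)$ in $L^2$, and
\begin{equation}\label{expansion}
w(2\pi)=U\big[a+w_1+B(a,a)+2B(a,w_1)\big]+R,\qquad\|R\|_k\lesssim\ell^3k^{-3}.
\end{equation}
\end{lemma}

\begin{proof}
Write $w=\xi+\varrho$ with $\xi=e^{\tau\cA}a$. Consider the set of $\varrho\in C([0,2\pi];X)$ such that
\[
\sup_\tau\|\varrho\|_k+k^{-3/4}\|\varrho\|_{L^4L^\infty}\le Ck^{-2+3\gamma}.
\]
It is complete for the metric of $L^\infty L^2$, and on it $\|w\|_{L^4L^\infty}\lesssim\ell/k$. By Lemma \ref{l-basic} and the bound $\|F_3(w)\|_k\lesssim\|w\|_{L^\infty}^2\|w\|_k$, the four terms
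\[
F_2(\xi,\xi),\qquad F_2(\xi,\varrho),\qquad F_2(\varrho,\varrho),\qquad F_3(w)
\]
are bounded in $L^1([0,2\pi];\|\cdot\|_k)$ by constant multiples of
\[
\ell^2k^{-2},\qquad\ell k^{-3+3\gamma},\qquad k^{-13/4+6\gamma}\le k^{-3},\qquad\ell^3k^{-3},
\]
respectively. So the Duhamel map preserves the set when $C$ is a large constant. It is a contraction in $L^\infty L^2$, with constant $O(\ell/k)$. This gives existence, continuity and \eqref{close}.

The same bounds give $\|\varrho-e^{\tau\cA}w_1\|_k\lesssim\ell^2k^{-2}$. Replacing $F_2(\xi,\varrho)$ by $F_2(\xi,e^{\tau\cA}w_1)$ in Duhamel's formula therefore costs $O(\ell^3k^{-3})$, and \eqref{expansion} follows.
\end{proof}

The next lemma describes the quadratic terms in \eqref{expansion}. Sequences are extended by zero to $n=-1$.

\begin{lemma}\label{l-quad}
\textup{(i)} For real sequences $a,y$, we have $PB(a,a)=D(a)$ and $2PB(a,iy)=iY(a)y$, where
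\[
D(a)_n=g_{n-1}a_{n-1}^2-2g_na_na_{n+1},\qquad(Y(a)y)_n=2g_{n-1}a_{n-1}y_{n-1}-2g_na_ny_{n+1}+2g_na_{n+1}y_n .
\]
In particular, $\sum N_n^2a_nD(a)_n=0$ and $\langle Y(a)y,y\rangle=2\sum g_na_{n+1}y_n^2$.

\textup{(ii)} There is a real-bilinear map $\Psi$ on chain vectors, with values in $QX$, such that
\[
(1-U)\Psi(f,f')=UQB(f,f'),\qquad\|\Psi(f,f')\|_t\lesssim\ell^2[f]_t[f']_t .
\]

\textup{(iii)} For real $a$ and $\zeta\in QX$, write $2QB(a,\zeta)=\sum a_nB_n\zeta$. Then $\|B_n\|\lesssim1$ and $\|[\Lambda_M,B_n]\|\lesssim\min\{1,N_n^2/M^2\}$. Moreover, there are uniformly bounded real quadratic forms $K_n$ on $QX$ such that
\begin{equation}\label{cobound}
\Re\langle B_n\zeta,\zeta\rangle_{\ell^2}=K_n(\zeta)-K_n(U\zeta).
\end{equation}
\end{lemma}

\begin{proof}
(i) The integral defining $PB(f,f)$ retains only the resonant monomials of $H_3$ on the chain. Since $2^j+2^{j'}=2^{j''}$ forces $j=j'=j''-1$, their sum is $\sum\Gamma_n\Re(z_n^2\bar z_{n+1})$. The coefficients are real because $H_3(\bar z)=H_3(z)$. With our normalization, this gives
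\[
PB(f,f)_n=g_{n-1}f_{n-1}^2-2g_n\bar f_nf_{n+1},
\]
and the claims follow.

(ii) Let $f,f'$ be unit vectors supported on the modes $n,n'$. Then $QF_2(e^{\tau\cA}f,e^{\tau\cA}f')=\sum e^{-i\nu\tau}F_\nu$, where $\nu=\pm\omega_n\pm\omega_{n'}$ and $\|F_\nu\|\lesssim1$. Put $\Psi_\nu=-i(\Omega-\nu)^{-1}F_\nu$. By (R4), $\|\Psi_\nu\|\lesssim1$, and therefore $\|\Omega\Psi_\nu\|\lesssim\omega_n+\omega_{n'}$.

The function $\sum e^{-i\nu\tau}\Psi_\nu$ is a $2\pi$-periodic solution of $\dot\zeta=\cA\zeta+\sum e^{-i\nu\tau}F_\nu$. Hence its initial value $\Psi(f,f')=\sum\Psi_\nu$ satisfies the required identity. Also $\|\Lambda_M\Psi(f,f')\|\lesssim\min\{1,(N_n^2+N_{n'}^2)/M^2\}$. We extend $\Psi$ by bilinearity and use \eqref{sums} and \eqref{besov}.

(iii) We have $B_n=\int_0^{2\pi}e^{-\tau\cA}(-iS_n(\tau))e^{\tau\cA}d\tau$, where $S_n(\tau)$ is the restriction to $QX$ of the Hessian of $H_3$ at the $n$th mode. It is real-symmetric, bounded by (R1), and a linear combination of $\cos\omega_n\tau$ and $\sin\omega_n\tau$.

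Integrating the derivative of the integrand over $[0,2\pi]$ expresses $[\cA,B_n]$ through boundary terms and $\dot S_n$. Thus $\|[\cA,B_n]\|\lesssim\omega_n$. The commutator bound follows from
\[
[\Lambda_M,B_n]=-M^2(\cA-M^2)^{-1}[\cA,B_n](\cA-M^2)^{-1}.
\]

The complex-linear part of $S_n$ is Hermitian and does not contribute to $\Re\langle B_n\zeta,\zeta\rangle$. Consequently, with $\zeta(\tau)=e^{-i\tau\Omega}\zeta$,
\[
\Re\langle B_n\zeta,\zeta\rangle=\Re\sum_\pm\int_0^{2\pi}e^{\pm i\omega_n\tau}C_\pm(\zeta(\tau),\zeta(\tau))\,d\tau
\]
for some bounded complex-bilinear forms $C_\pm$. Choose $\kappa\in L^1(\mathbb R)$ with $\int\kappa(\tau)e^{-i\lambda\tau}d\tau=1/(i\lambda)$ for $|\lambda|\ge\delta_0$, and set
\[
K_\pm(\zeta)=\int_{\mathbb R}\kappa(\tau)e^{\pm i\omega_n\tau}C_\pm(\zeta(\tau),\zeta(\tau))\,d\tau .
\]
These forms are bounded. By (R3), their matrix elements are those of $C_\pm$ divided by $i(\omega_\alpha+\omega_{\alpha'}\mp\omega_n)$. Hence $e^{\pm i\omega_n\tau}K_\pm(\zeta(\tau))$ has derivative $-e^{\pm i\omega_n\tau}C_\pm(\zeta(\tau),\zeta(\tau))$. This proves \eqref{cobound} with $K_n=\Re(K_++K_-)$.
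\end{proof}

We turn to the dyadic model. In the variables $A_n=ta_n$ and $\tau=\log(t/k_0)$, the equation $\dot a=D(a)$ becomes $A'=A+D(A)$. In the next two lemmas, the functions $A_n(\tau)$ are nonnegative, uniformly bounded and uniformly Lipschitz.

\begin{lemma}\label{l-upper}
There is an absolute constant $C_0$ with the following property. If $|g_n-1|\le\frac1{20}$, $A_n(0)\le1$ and $|A_n'-A_n-D(A)_n|\le1$ for all $n$, then $A_n\le C_0$ for all $n$.
\end{lemma}

\begin{proof}
Fix $m$ and write $\langle f_n\rangle=\sum_n(3/4)^{|n-m|}f_n$. Consecutive weights have ratio at most $4/3$, so
\begin{align*}
\langle A_n^2\rangle'&\le2\langle A_n^2+A_n\rangle-\langle A_n^2A_{n+1}\rangle,\\
\langle A_nA_{n+1}\rangle'&\ge\big\langle g_nA_n^3-2g_nA_nA_{n+1}^2-2g_{n+1}A_nA_{n+1}A_{n+2}-A_n-A_{n+1}\big\rangle .
\end{align*}
By Young's inequality, for any $\lambda>0$ both $A_nA_{n+1}^2$ and $A_nA_{n+1}A_{n+2}$ are at most $\lambda(A_{n+1}^3+A_{n+2}^3)+C_\lambda A_n^2A_{n+1}$. Thus
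\[
\langle A_nA_{n+1}\rangle'\ge\tfrac12\langle A_n^3\rangle-C\langle A_n^2A_{n+1}+A_n\rangle .
\]
For a small absolute $\kappa>0$, the quantity $\mathcal M=\langle A_n^2-\kappa A_nA_{n+1}\rangle$ is comparable to $\langle A_n^2\rangle$. By H\"older's inequality, it satisfies $\mathcal M'\le C(1+\mathcal M)-C^{-1}\mathcal M^{3/2}$. Hence $A_m^2\lesssim\mathcal M\lesssim1$.
\end{proof}

The $m$th amplitude is drained at the rate $2a_{m+1}$. The errors will accumulate to size nearly $t^{-2}$, so we need the mean of $A_{m+1}$ to be strictly less than one whenever $A_m$ is small.

\begin{lemma}\label{l-dip}
There are absolute constants $\eta,T>0$ with the following property. Suppose that on an interval of length $T$ we have $A_m\le\eta$ and, for all $n>m$,
\[
A_n\le C_0,\qquad|A_n'-A_n-A_{n-1}^2+2A_nA_{n+1}|\le\eta .
\]
Then the mean of $A_{m+1}$ over this interval is at most $0.9$.
\end{lemma}

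\begin{proof}
Otherwise, there are counterexamples with $\eta\to0$ and $T\to\infty$. Put $v_n=A_{m+1+n}$ for $n\ge-1$. The time averages converge along a subsequence to a probability measure on a product of copies of $[0,C_0]$. Denote its expectation by $\E$. Then $v_{-1}=0$ almost surely, $\E v_0\ge0.9$, and
\begin{equation}\label{stat}
\E\big[f'(v_n)(v_n+v_{n-1}^2-2v_nv_{n+1})\big]=0,\qquad f\in C^1,\quad n\ge0 .
\end{equation}
Let $I_n=\E v_n$, $J_n=\E v_n^2$, $\Phi_n=\E v_n^2v_{n+1}$ and $d_n=\E v_{n+1}(v_n-1)^2\ge0$. Taking $f(v)=v$ and $f(v)=v^2$ gives
\begin{equation}\label{moments}
I_n+J_{n-1}=2\E v_nv_{n+1},\qquad J_n+\Phi_{n-1}=2\Phi_n .
\end{equation}
It follows that $d_n=(J_n-J_{n-1})-(\Phi_n-\Phi_{n-1})+(I_{n+1}-I_n)$, and so
\[
I_0+d_0+\dots+d_n=J_n-\Phi_n+I_{n+1}.
\]
The right side is bounded, so the left side converges to some $\lambda$, and $d_n\to0$. By the Cauchy--Schwarz inequality, $\E v_nv_{n+1}-I_{n+1}\to0$ and $\Phi_n-I_{n+1}\to0$. Therefore $J_n\to\lambda$.

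The first identity in \eqref{moments} now gives $2I_{n+1}-I_n\to\lambda$, whence $I_n\to\lambda$. Since $I_n^2\le J_n$, we have $\lambda\le1$. In particular,
\begin{equation}\label{budget}
I_0+d_1\le1 .
\end{equation}

Next, \eqref{stat} with $n=1$ and $f'(v)=(1-v)_+^2$ gives $\E v_0^2(1-v_1)_+^2\le2d_1$. Also, by \eqref{moments},
\[
I_0=2\E v_0v_1\ge2I_0-2\E v_0(1-v_1)_+ .
\]
Hence $I_0\le2\sqrt{2d_1}$. By \eqref{budget}, $I_0+I_0^2/8\le1$, which is false for $I_0\ge0.9$.
\end{proof}

From now on, $\eps$ is so small that (R2) gives $|g_n-1|\le\min\{1/20,\ \eta/(6C_0^2)\}$.

\begin{proposition}\label{p-dyadic}
There is $C_*=C_*(s)$ such that the following holds for large $k_0$. Let $r^k$, $k\ge k_0$, be real sequences with $[r^k]_k\le k^{-3+2\gamma}$. Then the solution of
\begin{equation}\label{dyadic}
a^{k+1}=a^k+D(a^k)+r^k,\qquad a_n^{k_0}=k_0^{-1}N_n^{-s},
\end{equation}
satisfies, for all $k\ge k_0$,
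\begin{equation}\label{abounds}
0<a_n^k\le C_*k^{-1}\varpi_n(k),\qquad\sum_nN_n^2(a_n^k)^2\sim k_0^{-2}.
\end{equation}
\end{proposition}

\begin{proof}
Let $\lambda_n(k)=k_0^{-1}N_n^{-s}\min\{1,T_n/k\}^{1.9}$. We prove by induction that
\[
c_*\lambda_n(j)\le a_n^j\le C_*j^{-1}\varpi_n(j),
\]
with constants $c_*\le1\le C_*$ to be fixed. Assume this for $k_0\le j\le k$. Below, the threshold for $k_0$ may depend on $c_*$ and $C_*$, but the implicit constants depend only on $s$.

\emph{Positivity.} Since $s+2\gamma<2$ and $2\gamma<0.1$, splitting the sum at $j=T_n$ gives
\[
\sum_{j\ge k_0}j^{-3+2\gamma}\varpi_n(j)/\lambda_n(j)\lesssim k_0^{-1+2\gamma}.
\]
Now $a_n^{j+1}\ge a_n^j\big(1-2g_na_{n+1}^j-|r_n^j|/a_n^j\big)$. Taking logarithms, we obtain for large $k_0$
\begin{equation}\label{drain}
a_n^{j_2}\ge\tfrac12a_n^{j_1}\exp\Big(-2g_n\sum_{j_1\le j<j_2}a_{n+1}^j\Big)>0,\qquad k_0\le j_1\le j_2\le k+1 .
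\end{equation}

\emph{Upper bounds.} Let $a(t)$ be the piecewise linear interpolation of the $a^j$ on $[k_0,k+1]$. For large $k_0$, it satisfies $\dot a=D(a)+\tilde r$ with $[\tilde r(t)]_t\le2t^{-3+2\gamma}$. By Lemma \ref{l-quad}(i),
\[
\Big|\frac d{dt}\Big(\sum N_n^2a_n^2\Big)^{1/2}\Big|\le\Big(\sum N_n^2\tilde r_n^2\Big)^{1/2}\lesssim\mu\, t^{-3+2\gamma}.
\]
The integral of the right side is $O(k_0^{-2+2\gamma})$. This proves the second bound in \eqref{abounds}, and in particular $a_n\lesssim1/T_n$.

The functions $A_n=ta_n$ satisfy $A'=A+D(A)+t^2\tilde r$, so Lemma \ref{l-upper} gives $a_n\le C_0/t$. For $t\le T_n$, we integrate $\dot a_n\le g_{n-1}a_{n-1}^2+|\tilde r_n|$ to find
\[
a_n(t)\lesssim k_0^{-1}N_n^{-s}+tT_n^{-2}\lesssim t^{-1}\varpi_n(t).
\]
These two bounds determine $C_*$.

\emph{Lower bound.} Since $a_{n+1}\lesssim1/T_n$, inequality \eqref{drain} gives $a_n^j\gtrsim\lambda_n(j)$ for $j\le\min\{\lceil T_n\rceil,k+1\}$. Suppose that $k+1>\lceil T_n\rceil$. Let $j_1$ be the last $j\in[\lceil T_n\rceil,k+1]$ with $ja_n^j\ge\eta/2$, or let $j_1=\lceil T_n\rceil$ if there is none. In both cases $a_n^{j_1}\gtrsim\lambda_n(j_1)$.

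For $j_1+1\le t\le k+1$ we have $A_n\le\eta$. Applying Lemma \ref{l-dip} on consecutive intervals, we get
\[
\sum_{j_1\le j\le k}a_{n+1}^j\le0.9\log\frac{k+1}{j_1}+O(1).
\]
Since $1.8g_n\le1.9$, inequality \eqref{drain} yields $a_n^{k+1}\gtrsim\lambda_n(k+1)$. This determines $c_*$ and closes the induction.
\end{proof}

\section{Resonant Chain: Proof of Theorem \ref{t-chain}}\label{s-chain}

The potential has three tasks. Its lowest harmonics lower the frequencies on the axes and diagonals of $\Z^2$ relative to the others. Finitely many further harmonics remove low-frequency accidents. A lacunary tail then tunes the chain exactly.

\vskip 2mm
\noindent\emph{Step 1: A family of potentials.} Let $S_m=\{j\in\Z^2:|j|^2=m\}$. For an integer $m_0\ge4$, let
\[
\cT=\{m>m_0:\ m=2^k\text{ or }m=9\cdot2^k\text{ for some }k\ge0\}.
\]
For $m\in\cT$, the set $S_m$ consists of four points, on the axes or on the diagonals. Let $\mathcal K$ be the set of nonzero $K$ of the form $(2k,0)$, $(0,2k)$ or $(k,\pm k)$ with $|K|^2\le2m_0$. We take
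\begin{gather*}
W=W_0+W^\flat+100\eps^2\sum_{K\in\mathcal K}e^{iK\cdot x}+\sum_{m\in\cT}\xi_m\sum_{K\in S_{2m}}e^{iK\cdot x},\\
W^\flat=W_1\sum_{K\in S_1}e^{iK\cdot x}+W_2\sum_{K\in S_2}e^{iK\cdot x}.
\end{gather*}
The real parameters range over the set
\begin{equation}\label{box}
W_1,W_2>0,\qquad|W_1^2-\eps^2/2|\le\eps^{5/2},\qquad|W_2^2-\eps^2|\le\eps^{5/2},\qquad|\xi_m|\le C_1\eps^2m^{-1/2}.
\end{equation}
The constant $W_0$ is chosen so that the lowest eigenvalue of $L$ is zero. By \eqref{ground},
\begin{equation}\label{W0}
W_0=4W_1^2+2W_2^2+O(\eps^3)=4\eps^2+o(\eps^2).
\end{equation}

The absolute constant $C_1$ is fixed in Step 4. We then take $m_0$ so large that the lacunary part of $W$ is at most $\eps^2/20$ in $L^\infty$, and finally we take $\eps$ small. Then $\|W\|_\cW\lesssim\eps$ with an absolute constant.

\vskip 2mm
\noindent\emph{Step 2: Location of all frequencies.} By \eqref{coeff}, $\Omega^2$ lies between the operators $L(L-2\rho\pm C\eps^3)$. By the min--max principle, $\omega_\alpha=\lambda_\alpha-\rho+O(\eps^3)$, where the $\lambda_\alpha$ are the eigenvalues of $L$ on $X$.

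Let $P_m$ project onto the symmetric functions with Fourier support in $S_m$, and let $R_m=(-\Delta-m)^{-1}(1-P_m)$. Distinct eigenvalues of $-\Delta$ are at least one apart. The Schur complement formula therefore shows that the eigenvalues of $L$ near $m$ are, with multiplicity, those of $m+P_mWP_m-P_mWR_mWP_m$, up to errors $O(\|W\|_{L^\infty}^3)$ uniform in $m$. So the frequencies near $m$, which we call the \emph{cluster} $m$, are $m+d$, where $d$ runs through the eigenvalues of
\begin{equation}\label{eff}
P_mWP_m-\rho-P_mW^\flat R_mW^\flat P_m,
\end{equation}
up to errors $O(\eps^3)$.

The range of $P_m$ has an orthogonal basis indexed by the orbits in $S_m$ of the symmetry group. We call an orbit
\begin{itemize}
\item \emph{near} if it contains a point with $j_1=1$ or $j_1+j_2\in\{1,2\}$, or if it lies on the axes or diagonals and $m\le m_0$;
\item \emph{exceptional} if it lies on the axes or diagonals and $m>m_0$;
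\item \emph{regular} otherwise.
\end{itemize}
Each $S_m$ contains at most one exceptional orbit, and it contains one only if $m$ is a square or twice a square.

Consider the first term in \eqref{eff}. If $K\ne0$ lies on an axis or a diagonal and $|j+K|=|j|$, then $j+K$ is a mirror image of $j$ and belongs to the same orbit. This cannot happen for $K\in S_1$, by parity. Every near orbit contains two points whose difference is in $\mathcal K$. Hence $W^\flat$ and the sum over $\mathcal K$ contribute a nonnegative diagonal matrix, whose entries at near orbits are at least $100\eps^2$.

Consider next the operator $P_mW^\flat R_mW^\flat P_m$, whose norm is at most $64\eps^2$. If $j$ is not in a near orbit and $K,K'\in S_1\cup S_2$, then $|j+K+K'|=|j|$ forces $K+K'=0$. The orbit of $j$ therefore gives an eigenvector, with eigenvalue
\[
\sum_{K\in S_1\cup S_2}\frac{|\widehat{W^\flat}(K)|^2}{|K|^2+2j\cdot K}=\sum_{K\in S_1\cup S_2}\frac{|K|^2\,|\widehat{W^\flat}(K)|^2}{|K|^4-4(j\cdot K)^2}.
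\]
The terms on the right with $j\cdot K\ne0$ are negative. So this eigenvalue is negative for a regular orbit. For an exceptional one, it is at most $\max\{2W_1^2,W_2^2\}=\eps^2+o(\eps^2)$.

Finally, $W_0-\rho=\eps^2+o(\eps^2)$. By the min--max principle, every frequency in the cluster $m$ has the form $m+d$ with $|d|\lesssim\eps$ and
\begin{equation}\label{shift}
d\ge0.9\eps^2,
\end{equation}
except possibly the lowest frequency of a cluster containing an exceptional orbit. We call that frequency exceptional; it satisfies $d\ge-0.1\eps^2$.

\vskip 2mm
\noindent\emph{Step 3: The clusters $m\in\cT$.} All constants in this step are absolute, except in \eqref{Edir}. Put $N=\sqrt m$, $e_m=\frac12\sum_{j\in S_m}e^{ij\cdot x}$ and $\|\cdot\|_*=\|\cdot\|_{\cW(S_m)}$. The cluster consists of a single frequency $\omega=\omega(m)$, with eigenfunctions $p,q$. Let
\[
\tilde q=q+\frac{2\langle bp,\ph\rangle}{\rho\omega}\ph,\qquad f_\pm=\frac{p\pm\tilde q}2,\qquad Z=W+b .
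\]
Then $L\tilde q=\omega p$ and $(L+2b)p=\omega\tilde q$, that is,
\begin{equation}\label{bdg}
(-\Delta+Z-\omega)f_+=-bf_-,\qquad(-\Delta+Z+\omega)f_-=-bf_+ .
\end{equation}
We divide the first equation by $|j|^2-\omega$ for $j\notin S_m$, and the second by $|j|^2+\omega$. With $\kappa=\langle f_+,e_m\rangle$, this gives
\[
\|f_+-\kappa e_m\|_*+m\|f_-\|_*\lesssim\eps(\|f_+\|_*+\|f_-\|_*).
\]
Since $\|f_+\|_{L^2}^2-\|f_-\|_{L^2}^2=\langle p,q\rangle=1$, we may assume that $\kappa=1+O(\eps)$. Also $\|q-\tilde q\|_*\lesssim\eps^2/N$. Therefore
\begin{equation}\label{local}
\|f_+-e_m\|_*+m\|f_-\|_*+\|p-e_m\|_*+\|q-e_m\|_*\lesssim\eps .
\end{equation}
By \eqref{bdg}, the $C^2$ norms of $p$ and $q$ are $O(m)$.

Fix $J\in S_m$, and let $Z^\parallel$ be the part of $Z$ with frequencies orthogonal to $J$. Let $\chi$ be the ground state of $-\Delta+Z^\parallel$ with mean one, and let $E_m$ be its eigenvalue. The frequencies of $\chi$ are also orthogonal to $J$. The number $E_m$ takes only two values, according to whether $J$ is on an axis or on a diagonal. By \eqref{ground} and \eqref{W0}, these are
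\begin{equation}\label{Edir}
E_{\rm ax}=2W_1^2+2W_2^2-3\eps^2+O(\eps^3),\qquad E_{\rm di}=4W_1^2+W_2^2-3\eps^2+O(\eps^3).
\end{equation}
We claim that, with an absolute constant $C_2$,
\begin{equation}\label{asymp}
\big|\omega(m)-m-E_m-2\xi_m-\xi_{2m}\big|\le C_2\eps^2/N .
\end{equation}

The function $\psi=e^{iJ\cdot x}\chi$ satisfies $(-\Delta+Z^\parallel)\psi=(m+E_m)\psi$. Pairing \eqref{bdg} with it, we obtain
\[
(\omega-m-E_m)\langle f_+,\psi\rangle=\sum_{K\cdot J\ne0,\ l\cdot J=0}\hat Z(K)\hat\chi(l)\hat f_+(J+l-K)+O(\eps^3/m),
\]
where $\langle f_+,\psi\rangle=\frac12+O(\eps)$. The terms with $l=0$ and $J-K\in S_m$ have $K=2J$ or $K=J\pm J^\perp$. Their sum is $\frac\kappa2(2\xi_m+\xi_{2m})+O(\eps^3/N)$. The other terms contribute $O(\eps^2/N)$, as we now check.
\begin{itemize}
\item Let $|K|+|l|\ge N/2$. The sum of $|\hat Z(K)\hat\chi(l)|$ over such terms with $l\ne0$ is $O(\eps^2/N)$. For $l=0$, it is $O(\eps/N)$, and $|\hat f_+(J-K)|\lesssim\eps$.
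\item Let $|K|+|l|<N/2$ and $|l-K|\ge\sqrt N/2$. The sum of $|\hat Z(K)\hat\chi(l)|$ is $O(\eps N^{-1/2})$. The point $j=J+l-K$ is at distance $|l-K|$ from $S_m$, so $|\hat f_+(j)|\lesssim\eps N^{-1/2}$ by \eqref{local}.
\item Let $|l-K|<\sqrt N/2$. Since $|K\cdot J|\ge N/\sqrt2$, the point $j=J+l-K$ satisfies $||j|^2-m|\ge N$. Hence $|\hat f_+(j)|\lesssim\eps/N$ by \eqref{bdg}, and the sum of $|\hat Z(K)\hat\chi(l)|$ is $O(\eps)$.
\end{itemize}
This proves \eqref{asymp}.

\vskip 2mm
\noindent\emph{Step 4: Choice of the parameters.} Let $d_m=0$ if $m=2^k$, and $d_m=\eps^2m^{-1/2}$ if $m=9\cdot2^k$. Consider the map
\[
\xi_m\mapsto\xi_m-\tfrac12\big(\omega(m)-m-E_m-d_m\big),\qquad\begin{pmatrix}W_1^2\\W_2^2\end{pmatrix}\mapsto\begin{pmatrix}W_1^2\\W_2^2\end{pmatrix}-\begin{pmatrix}2&2\\4&1\end{pmatrix}^{-1}\begin{pmatrix}E_{\rm ax}\\E_{\rm di}\end{pmatrix}.
\]
By \eqref{Edir}, the new value of $(W_1^2,W_2^2)$ is $(\eps^2/2,\eps^2)+O(\eps^3)$. By \eqref{asymp}, the new $\xi_m$ is bounded by $\frac12(C_1/\sqrt2+C_2+1)\eps^2m^{-1/2}$. So the map preserves \eqref{box} if $C_1=C_2+1$.

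The set \eqref{box} is compact and convex in the product topology. The map is continuous, because $W$ depends continuously on the parameters in $L^\infty$. The Schauder--Tychonoff theorem provides a fixed point, at which $E_{\rm ax}=E_{\rm di}=0$ and
\begin{equation}\label{tuned}
\omega(m)=m+d_m,\qquad m\in\cT .
\end{equation}

\vskip 2mm
\noindent\emph{Step 5: Verification.} Let $2^{n_0}$ be the first power of two exceeding $m_0$, and let $\delta_0=0.8\eps^2$. Property (R1) follows from \eqref{tuned} and Step 3.

For (R2), we insert \eqref{coeff} and \eqref{local} into \eqref{H3}. Since $\langle b\ph,p\rangle=\langle(b+\rho)\ph,p\rangle$, the second term of \eqref{H3} contributes $O(\eps\sqrt\rho)$. The first contributes $-\sqrt\rho\,(\int e_m^2e_{2m}+O(\eps))$ with $m=\omega_n$, and $\int e_m^2e_{2m}=1$.

For (R3), we need only consider clusters $m,m'$ with $m+m'=\omega_n$. By \eqref{shift}, the claim holds unless both frequencies are exceptional. In that case, each of $m,m'$ is a square or twice a square. By descent, the equation $j^2+j'^2=2^k$ has only solutions with $j=j'$ in positive integers, and $j^2+2j'^2=2^k$ has none. So $m=m'$ is a power of two exceeding $m_0$, and both modes belong to the chain.

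For (R4), by \eqref{shift} we need only consider an exceptional frequency in the cluster $\nu>0$, where $\nu$ is not a power of two. Then $\nu=m(2^k\pm1)$, where $m$ is the smaller of $\omega_n,\omega_{n'}$, and $2^k\pm1$ is an odd square greater than one. The only such square is $2^3+1$. Thus the three modes lie in the clusters $m$, $8m$ and $9m$, and $\omega_\alpha-\nu=\eps^2(9m)^{-1/2}$ by \eqref{tuned}.

The sum of a point of $S_m$ and a point of $S_{8m}$ has squared length $5m$ or $13m$. It is therefore at distance at least $\sqrt m/2$ from $S_{9m}$. By \eqref{coeff} and \eqref{local}, the first term of \eqref{H3} contributes $O(m^{-1/2})$ to $H_3(w_n,w_{n'},w_\alpha)$. So does the second, since $\langle b\ph,p\rangle=O(m^{-1/2})$ for each of the three modes. This proves (R4) and Theorem \ref{t-chain}. \qed

\section{Complete Cascade: Proof of Theorems \ref{t-main} and \ref{t-metric}}\label{s-main}

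Let $W$ be given by Theorem \ref{t-chain}. We apply Section \ref{s-est} with an exponent $s<2$ strictly larger than the one in the theorems, and with $k_0=\lceil1/\delta\rceil$. We look for an orbit of the time-$2\pi$ map of \eqref{weq} of the form
\[
w^k=a^k+iy^k+\zeta^k,\qquad k\ge k_0,
\]
where $a^k,y^k$ are real sequences and $\zeta^k\in QX$. The component $a$ will be found forward in time, and $y,\zeta$ backward from infinity.

\vskip 2mm
\noindent\emph{Step 1: The fixed point problem.} Let $\mathcal C$ be the set of sequences $(a^k,y^k,\zeta^k)_{k\ge k_0}$ with
\[
0\le a_n^k\le C_*k^{-1}\varpi_n(k),\qquad[y^k]_k\le k^{-2+2\gamma},\qquad\|\zeta^k\|_k\le k^{-2+\gamma}.
\]
It is convex and compact for the product of the $L^2$ topologies. For an element of $\mathcal C$, Lemma \ref{l-map} applies with $w_1=iy^k+\zeta^k$ and produces remainders $R^k$. Define real sequences $r^k,\hat r^k$ by
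\[
r^k+i\hat r^k=P\big(2B(a^k,\zeta^k)+R^k\big).
\]
By Lemma \ref{l-basic}, for large $k_0$ we have $[r^k]_k+[\hat r^k]_k\le k^{-3+3\gamma/2}$. We will solve
\begin{align}
\tilde a^{k+1}&=\tilde a^k+D(\tilde a^k)+r^k,\label{ea}\\
\tilde y^{k+1}&=(1+Y(\tilde a^k))\tilde y^k+\hat r^k,\label{ey}\\
\tilde\zeta^{k+1}&=M_k\tilde\zeta^k+UQB(\tilde a^k,\tilde a^k+2i\tilde y^k)+QR^k,\qquad M_k=U\Big(1+\sum_n\tilde a_n^kB_n\Big).\label{ez}
\end{align}
By \eqref{expansion} and Lemma \ref{l-quad}, a fixed point of the map $(a,y,\zeta)\mapsto(\tilde a,\tilde y,\tilde\zeta)$ is an orbit.

We solve \eqref{ea} by Proposition \ref{p-dyadic}. Then $\tilde a$ satisfies \eqref{abounds}, and $[\tilde a^{k+1}-\tilde a^k]_k\lesssim k^{-2}$.

\vskip 2mm
\noindent\emph{Step 2: The imaginary part.} Since $\tilde a^k\ge0$, Lemma \ref{l-quad}(i) shows that $\|(1+Y(\tilde a^k))^{-1}\|\le1$ on $\ell^2$. Hence
\[
\tilde y^k=-\sum_{j\ge k}(1+Y(\tilde a^k))^{-1}\cdots(1+Y(\tilde a^j))^{-1}\hat r^j
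\]
solves \eqref{ey}, and $\|\tilde y^k\|_{\ell^2}\lesssim\ell k^{-2+3\gamma/2}$. As $[Y(\tilde a^k)\tilde y^k]_k\lesssim k^{-1}\|\tilde y^k\|_{\ell^2}$, the equation gives
\[
[\tilde y^{k+1}-\tilde y^k]_k\lesssim\ell k^{-3+3\gamma/2}.
\]
We sum these increments from $k$ to $\infty$, using $\varpi_n(j)\le(j/k)^s\varpi_n(k)$ and $s+3\gamma/2<2$. The result is $[\tilde y^k]_k\lesssim\ell k^{-2+3\gamma/2}$, which is at most $k^{-2+2\gamma}$ for large $k_0$.

\vskip 2mm
\noindent\emph{Step 3: The modes outside the chain.} Put $\psi^k=\Psi(\tilde a^k,\tilde a^k+2i\tilde y^k)$, so that $\|\psi^k\|_k\lesssim\ell^2k^{-2}$. With $\tilde\zeta^k=\psi^k+\phi^k$, equation \eqref{ez} becomes
\begin{equation}\label{ephi}
\phi^{k+1}=M_k\phi^k+\Theta^k,\qquad\Theta^k=\psi^k-\psi^{k+1}+2UQB(\tilde a^k,\psi^k)+QR^k .
\end{equation}
By the bounds on the increments of $\tilde a$ and $\tilde y$, and by Lemma \ref{l-basic}, we have $\|\Theta^k\|_k\lesssim\ell^3k^{-3}$.

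The forms $\mathcal Q_k(\phi)=\|\phi\|^2+2\sum_n\tilde a_n^kK_n(\phi)$ are comparable to $\|\phi\|^2$. By \eqref{cobound}, the terms linear in $\tilde a^k$ cancel in $\mathcal Q_{k+1}(M_k\phi)-\mathcal Q_k(\phi)$, and so
\[
\mathcal Q_{k+1}(M_k\phi)=\big(1+O(\ell^2k^{-2})\big)\mathcal Q_k(\phi).
\]
Thus the products $M_k^{-1}\cdots M_j^{-1}$ are uniformly bounded on $QX$. Consequently,
\[
\phi^k=-\sum_{j\ge k}M_k^{-1}\cdots M_j^{-1}\Theta^j
\]
is the unique solution of \eqref{ephi} tending to zero, and $\|\phi^k\|\lesssim\ell^3k^{-2}$.

The sequence $\Lambda_M\phi^k$ also tends to zero. It solves \eqref{ephi} with the source $\Lambda_M\Theta^k+[\Lambda_M,M_k]\phi^k$. By Lemma \ref{l-quad}(iii) and \eqref{sums}, this source is $O(\ell^3k^{-3}(\mu/M)^s)$. Since $s<2$, summation gives $\|\Lambda_M\phi^k\|\lesssim\ell^3k^{-2}(\mu/M)^s$. By \eqref{besov}, $\|\tilde\zeta^k\|_k\lesssim\ell^3k^{-2}$, which is at most $k^{-2+\gamma}$ for large $k_0$.

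\vskip 2mm
\noindent\emph{Step 4: Conclusion.} We have constructed a map from $\mathcal C$ to itself. It is continuous. Indeed, on $\mathcal C$ the convergence of $a^k$ or $y^k$ in $\ell^2$ implies convergence in $\ell^1$, the remainders are continuous by Lemma \ref{l-map}, and the series above converge uniformly. The Schauder--Tychonoff theorem gives a fixed point, and hence a solution $w$ of \eqref{weq} on $[0,\infty)$.

For $t=2\pi(k-k_0)+\tau$ with $0\le\tau\le2\pi$, estimate \eqref{close} reads
\begin{equation}\label{final}
\|w(t)-e^{\tau\cA}a^k\|_k\lesssim k^{-2+3\gamma}.
\end{equation}
In particular, $w$ is continuous with values in $H^\sigma$ for every $\sigma<s$.

Let $\sigma$ range over a compact subset of $[1,s)$, and write $\mu=k/k_0$. The first bound in \eqref{abounds} gives
\[
\sum_nN_n^{2\sigma}(a_n^k)^2\lesssim k^{-2}\mu^{2\sigma}=k_0^{-2}\mu^{2\sigma-2},\qquad\sum_{N_n\le\kappa\mu}N_n^2(a_n^k)^2\lesssim\kappa^2k_0^{-2}.
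\]
For a small fixed $\kappa$, the second bound in \eqref{abounds} then shows that the modes with $N_n>\kappa\mu$ carry at least half of $\sum N_n^2(a_n^k)^2$. So the first estimate above can be reversed, and by \eqref{sob}
\[
\|e^{\tau\cA}a^k\|_{H^\sigma}\sim k_0^{-1}\mu^{\sigma-1}.
\]
By \eqref{split}, the error in \eqref{final} is smaller than this by a factor $O(k^{-1+3\gamma})$ in $H^\sigma$. Since $\mu\sim1+\delta t$ and $|\beta-1|\lesssim\ell^2k^{-2}$, the function $v$ in \eqref{ansatz} satisfies \eqref{rate}.

Next, $\|e^{\tau\cA}a^k\|_{L^\infty}\lesssim\ell/k$, and the error in \eqref{final} tends to zero in $H^\sigma$ for $\sigma$ slightly larger than one. This gives \eqref{unif} for $v$.

For Theorem \ref{t-main}, take $c=1$, $V=W+\ph^2$ and $u=v$. Then $\|V\|_{C^\vartheta}\lesssim\eps$. The function $e^{-i\theta}u-\ph$ tends to zero uniformly and weakly in $H^1$. Conservation of energy therefore gives
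\[
E(u_0)=E(\ph)+\tfrac12\|\nabla(u-e^{i\theta}\ph)\|_{L^2}^2+o(1).
\]
The limit of the gradient term is positive by \eqref{rate} with $\sigma=1$.

For Theorem \ref{t-metric}, take $c=\rho/\ph^2$, $h=\ph^2/\rho$ and
\[
\mathfrak g=dx_1^2+dx_2^2+h(x_1,x_2)^2\,dx_3^2 .
\]
By \eqref{ground}, $\|h-1\|_{C^{2,\vartheta}}\lesssim\eps$. On functions independent of $x_3$ we have $\Delta_{\mathfrak g}=h^{-1}\nabla\cdot h\nabla$, and so $\sqrt h\,\Delta_{\mathfrak g}(v/\sqrt h)=-Lv$. It follows from \eqref{aux} that $u=e^{i\rho t}v/\sqrt h$ solves $iu_t+\Delta_{\mathfrak g}u=-|u|^2u$. Since $\ph/\sqrt h=\sqrt\rho$ and multiplication by $h^{\pm1/2}$ is bounded on $H^\sigma$ for $0\le\sigma\le2$, the estimates for $v$ pass to $u$, with phase $\theta(t)+\rho t$. \qed

\end{document}
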